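\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\theoremstyle{definition}
\newtheorem{step}{Step}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\Ta}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\Nb}{\mathcal N}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Localization at all energies for quantum graphs of quadratic growth}
\author{Claude}
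\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exponential and dynamical localization at all energies on metric and combinatorial graphs whose balls have volume at most $cr^2$. The graph need not be periodic, planar or doubling. The vertex conditions are arbitrary real local ones, and the background potential is arbitrary and bounded. The disorder consists of independent point interactions whose law contains a Cauchy component of arbitrarily small width. On a bounded energy interval the proof tolerates a small perturbation of this law. It therefore covers an open dense set of single site densities, including compactly supported ones. On such an interval the growth bound is needed only up to a finite radius.

\medskip\noindent MSC 2020: 82B44, 81Q10, 81Q35, 47B80

\noindent Keywords: Anderson localization, quantum graphs, volume growth, conductance, multiscale analysis
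\end{abstract}

\section{Introduction}

Interference can trap a quantum particle in a disordered medium \cite{An}. For spinless particles with time reversal symmetry, the scaling theory of \cite{AALR} predicts that in dimension at most two this happens at every energy, however weak the disorder. Graphs allow one to ask which property of the plane is responsible. A general graph has no translations and no planar topology, but it still has an exponent of volume growth. We show that, for a large class of random potentials, this exponent is enough.

The closest earlier results are the following.
\begin{enumerate}
\item On the metric graph over $\Z^d$, localization near spectral edges or at strong disorder was obtained for random potentials in \cite{EHS} and for random vertex couplings in \cite{KP}.
\item Radial trees, which reduce to one-dimensional operators, were treated in \cite{HP,DFS}.
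\item Schubert \cite{Sch} considered all metric graphs of uniform polynomial growth, with general vertex conditions. He obtained pure point spectrum with polynomially decaying eigenfunctions in a small interval at the bottom of the spectrum. Edge localization on Ahlfors regular graphs is studied in \cite{SWZ}.
\item A recent preprint of OpenAI \cite{O2} proves pure point spectrum at all energies for the Anderson model on $\Z^2$ with uniformly distributed potential. As noted in \cite{YY}, its estimates also give exponential decay of the eigenfunctions. The companion preprint \cite{O3} finds absolutely continuous spectrum on $\Z^3$ at weak disorder.
\end{enumerate}
The proof in \cite{O2} uses the square lattice throughout. It works on tori, constructs special cells in $\Z^2$, and studies the limit of an energy per unit area. None of this is available on a general graph.

We take the geometric setting of \cite{Sch} with growth degree two. In theorem \ref{thm:qg} and corollary \ref{cor:all} we obtain pure point spectrum on the whole real line, exponentially decaying eigenfunctions, and exponential dynamical localization on bounded energy intervals. Theorem \ref{thm:graph} gives the same for the Anderson model on every combinatorial graph of quadratic growth. Our disorder differs from that in \cite{Sch} and \cite{O2}; remark \ref{rem:limits} says what is not covered.

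The proof has four parts.
\begin{enumerate}
\item[(1)] A Cauchy variable whose value is still unknown acts as an absorbing \emph{port}. The scattering probabilities between ports form an electrical network. Revealing a variable lowers the expected energy of this network.
\item[(2)] We reveal the variables gradually, in an order chosen according to the current network. At each scale this leaves few ports and creates few long jumps.
\item[(3)] Quadratic growth then forces a typical port to communicate with boundedly many others. In this situation either the energy is small, or interference lowers it by a definite amount. Hence large annuli have small conductance.
\item[(4)] Annuli in series give decay of the resolvent faster than any power. This starts a fractional moment iteration.
\end{enumerate}
The use of Cauchy disorder as absorption goes back to Lloyd \cite{Ll}, and ports are the voltage probes of B\"uttiker \cite{Bu}. The scattering energy in (1) and the identity for closing one port are taken from \cite[section 3]{O2}. We extend that identity to partial closings and, in the spirit of \cite{Mi}, to exterior powers. Part (4) uses standard ideas from \cite{AM,ASFH,AENSS,AW}. Parts (2) and (3) are the new ones. No result of \cite{O2,O3} is assumed.

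Section \ref{s:model} introduces the model and reduces it to matrices. Sections \ref{s:ports} and \ref{s:ops} describe the ports and two operations on them. Section \ref{s:msa} contains the multiscale analysis. Decay of the resolvent follows in section \ref{s:res}, and localization in section \ref{s:loc}. We finish with examples.

\medskip\noindent\textbf{Notation.}\\
\begin{tabular}{lll}
$\X$, $J_e$ & impurities, cut segments & section \ref{s:rand}\\
$\rho$, $B(x,r)$, $h$ & distance, ball, matrix of a system & definition \ref{d:sys}\\
$S$, $P$, $m_z$ & scattering matrix, probabilities, coupling & section \ref{s:ports}\\
$K^f$, $\En(f)$, $Y_z(f)$ & commutator, energy, drift & section \ref{s:ports}\\
$e_z$, $M$, $\Ta_k$ & local energy, voltage matrix, tail & section \ref{s:ops}
\end{tabular}

\section{The model}\label{s:model}

\subsection{Metric graphs and boundary conditions}

Let $\Gamma$ be a connected metric graph with vertex set $V$ and edge lengths in $[l_-,l_+]\subset(0,\infty)$. As in \cite{Sch}, $\Lambda_r(v)$ denotes the union of the edges meeting the ball of radius $r$ around $v$. We assume
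\begin{equation}\label{geom}\tag{geom:quad}
\operatorname{vol}\Lambda_r(v)\le c_{\rm p}r^2\qquad\text{for all }v\in V\text{ and }l_-\le r\le r_0 .
\end{equation}
In particular the degrees are bounded. The case $r_0=\infty$ is uniform polynomial growth of degree two.

Let $F_v$ and $F_v'$ be the vectors of boundary values and of derivatives into the edges at $v$. We impose
\[
P_vF_v=0,\qquad L_vF_v=(1-P_v)F_v' .
\]
Here $P_v$ is a \emph{real} orthogonal projection and $L_v$ is a \emph{real} symmetric matrix on the range of $1-P_v$. No bound on $L_v$ is required. Let $\V$ be a bounded real potential on $\Gamma$.

\subsection{The random operator}\label{s:rand}

Let $\X\subset\Gamma$ be a set of \emph{impurities}. Each is an interior point of an edge or a vertex with Kirchhoff conditions. A closed edge contains at most three of them, and distinct points of $\X\cup V$ have distance at least $a>0$. At $x\in\X$ we require that $f$ is continuous and that its derivatives pointing away from $x$ add up to $\xi_xf(x)$.

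Let $H$ be the operator $-f''+\V f$ on the functions in $\bigoplus W^{2,2}$ that satisfy all these conditions, with the edges subdivided at $\X$. It is self-adjoint: on a metric graph with a positive lower bound on the edge lengths, any family of local conditions $(P_v,L_v)$ defines a self-adjoint Laplacian on this domain \cite[theorem 2.2]{LSV}.

Write $c_\gamma(s)=\gamma/(\pi(\gamma^2+s^2))$ for the Cauchy density of width $\gamma>0$.

\begin{ass}[disorder]\label{a:pot}
The $\xi_x$ are independent. They have densities $p_x$ with
\[
p_x(s)\le\frac{c_\varrho}{1+s^2}\qquad\text{and}\qquad \|p_x-\nu_x*c_\gamma\|_{L^1}\le\ep_0
\]
for some probability measures $\nu_x$.
\end{ass}

\begin{ass}[cut segments]\label{a:cut}
Let $I$ be a bounded open interval. Each edge $e$ contains an open segment $J_e$ between two consecutive impurities, such that the Dirichlet spectrum of $-d^2/dx^2+\V$ on $J_e$ has distance at least $b>0$ from $I$.
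\end{ass}

Some assumption of this kind is natural, since a wave that vanishes at all impurities does not feel them. Corollary \ref{cor:all} gives one placement of impurities that works near every energy.

\subsection{Reduction to matrices}\label{s:red}

\begin{defn}\label{d:sys}
A \emph{$(\theta,t,N)$-system} is a finite set $\Lambda$ with an integer valued pseudometric $\rho$ and a real symmetric matrix $h$, such that
\[
h_{xy}=0\ \text{ if }\rho(x,y)>1,\qquad |h_{xy}|\le t\ \text{ if }\rho(x,y)=1,
\]
and the closed balls satisfy $|B(x,r)|\le\theta r^2$ for $1\le r\le N$.
\end{defn}
Entries with $\rho(x,y)=0$ are unrestricted. A subset of a system is again a system.

Removing the segments $J_e$ splits $\Gamma$ into compact \emph{stars}, one for each vertex. For $x,y\in\X$, let $\rho(x,y)$ be the combinatorial distance between the vertices of their stars. Counting edges in \eqref{geom} gives $|B(x,r)|\le\theta r^2$ for $1\le r\le r_0/l_+-1$, with $\theta=12c_{\rm p}l_+^2/l_-$.

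Let $z$ lie outside the countable set of Dirichlet eigenvalues of the components of $\Gamma\setminus\X$. Data on $\X$ then extend uniquely to a solution of $-f''+\V f=zf$ on $\Gamma\setminus\X$ with the given vertex conditions. Let $h_{xy}(z)$ be minus the sum of the derivatives pointing away from $x$ of the extension of $\delta_y$. For real $z$ this matrix is real and symmetric, by Green's formula and the reality of the vertex conditions.

Different stars are coupled only across the segments $J_e$. By assumption \ref{a:cut}, for $z\in I$ the solutions on $J_e$ are bounded in $W^{2,2}$ by a constant times their boundary values. So $|h_{xy}(z)|\le t$ when $\rho(x,y)=1$, with $t$ independent of $z\in I$.

Let $\Lambda$ be the set of impurities in finitely many stars. Let $H_\Lambda$ be the operator on these stars and the adjacent segments, with Dirichlet conditions at the far ends. It has discrete spectrum, and its resolvent kernel satisfies
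\begin{equation}\label{e:krein}
(H_\Lambda-z)^{-1}(x,y)=(h(z)|_\Lambda+\xi)^{-1}(x,y),\qquad x,y\in\Lambda .
\end{equation}
For almost every $z\in I$, the matrix $h(z)|_\Lambda$ defines a $(\theta,t,r_0/l_+-1)$-system.

\section{Ports and scattering energies}\label{s:ports}

In sections \ref{s:ports} to \ref{s:msa} we work with one system, and the $\xi_x$ are independent with density $c_1$. Constants $C$ depend only on $\theta$ and $t$.

A \emph{state} is a diagonal matrix $\zeta$ with $\eta:=-\im\zeta\ge0$ for which $G=(h+\zeta)^{-1}$ exists. A site $z$ is a \emph{port} if $\eta_z>0$, and is \emph{closed} otherwise. Put
\[
S=1+2i\eta^{1/2}G\eta^{1/2},\qquad P_{xy}=|S_{xy}|^2,\qquad m_z=1-P_{zz}.
\]
The matrix $S$ is symmetric. It is unitary because $G-G^*=2iG^*\eta G$. So $P$ is symmetric and stochastic. For $f:\Lambda\to\mathbb C$ let
\begin{gather*}
K^f=[f,S],\qquad Y_z(f)=\sum_xP_{zx}(f_x-f_z),\\
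\En(f)=\tfrac12\|K^f\|_\HS^2=\tfrac12\sum_{x,y}P_{xy}|f_x-f_y|^2 .
\end{gather*}
The matrix $K^f$ is antisymmetric. With $\Psi=G(2\eta)^{1/2}$, the identities $[f,G]=G[h,f]G$ and $S^*\eta^{1/2}G=\eta^{1/2}G^*$ give
\begin{equation}\label{e:psi}
K^f=i\Psi^{T}[h,f]\Psi,\qquad S^*K^f=i\Psi^*[h,f]\Psi .
\end{equation}

The \emph{initial state} is $\zeta\equiv-i$, and $\En_0$ denotes its energy. We write $U^r$ for the $r$-neighborhood of $U\subset\Lambda$.

\begin{lem}\label{l:init}
If $f$ is $\lambda$-Lipschitz and vanishes off $U$, then $\En_0(f)\le C\lambda^2|U^1|$. If $u$ is real and $1$-Lipschitz, then $\sum_{x,y}P_{xy}(u_x-u_y)^4\le C|\Lambda|$ in the initial state.
\end{lem}
\begin{proof}
Here $\|G\|\le1$, and $[h,f]$ has entries only at distance one. The first claim follows from \eqref{e:psi}. The sum in the second claim equals $4\|[u,[u,G]]\|_\HS^2$, and
\[
[u,[u,G]]=2G[h,u]G[h,u]G+G[u,[h,u]]G .
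\]
Now use $\|[h,u]\|\le\theta t$, and the bound $C|\Lambda|^{1/2}$ for the Hilbert--Schmidt norms of $[h,u]$ and $[u,[h,u]]$.
\end{proof}

We realize $\xi_z$ as the first real point of a planar Brownian motion started at $-i$, independently for each $z$. The number $\zeta_z$ is the current position of this motion. A \emph{step} at a port $z$ runs the motion up to a stopping time, at the latest until it hits $\R$. If it does so, $z$ is closed and $\zeta_z=\xi_z$. The port and the stopping rule may depend on the past. By the strong Markov property, the unexplored parts of the motions remain independent Brownian motions.

Primes denote the state after a step at $z$. Put
\[
\omega=\frac{\zeta_z'-\zeta_z}{\zeta_z'-\bar\zeta_z},\qquad w=\frac{\omega}{1-\omega S_{zz}} .
\]
The variable $\omega$ is a stopped conformal Brownian motion in the unit disc, started at $0$. One computes
\[
1+(\zeta'_z-\zeta_z)G_{zz}=\frac{1-\omega S_{zz}}{1-\omega},\qquad \frac{\eta_z'}{\eta_z}=\frac{1-|\omega|^2}{|1-\omega|^2}.
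\]
The rank one resolvent formula therefore gives, for the columns of $\Psi$,
\[
\Psi'_x=\Psi_x+wS_{xz}\Psi_z\quad(x\ne z),\qquad \Psi_z'=c\,\Psi_z,\qquad |c|^2=\frac{1-|\omega|^2}{|1-\omega S_{zz}|^2}.
\]
Let $s=\sum_{x\ne z}S_{xz}\delta_x$, so that $|s|^2=m_z$. Let $W$ be the linear map that fixes $\delta_x$ for $x\neq z$ and sends $\delta_z$ to $ws+c\delta_z$. Then $\Psi'=\Psi W^T$, and
\begin{gather}
(K^f)'=WK^fW^T,\qquad S'_{xy}=S_{xy}+wS_{xz}S_{zy}\quad(x,y\ne z),\label{e:step}\\
m_z'=m_z|c|^2,\qquad m_z|w|^2+|c|^2=1+2\re(wS_{zz}).\label{e:norm}
\end{gather}
If $m_z>0$ or $|\omega|\le\frac12$, then $w$ is a bounded holomorphic function of $\omega$, so $\E w=0$. Expectations over a step are always conditional on the past.

The only other step we use is the closing of a port with $m_z=0$. It gives a state almost surely and changes no off-diagonal entry of $S$. For this step the terms containing $\E|w|^2$ below are read as zero.

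\begin{lem}\label{l:super}
In one step, $\E\,\En'(f)=\En(f)-\E|w|^2\,|Y_z(f)|^2$. Consequently, after any almost surely finite sequence of steps from the initial state,
\[
\E\,\En(f)\le\En_0(f),\qquad\text{and}\qquad \E\,\En(f)^2\le4\En_0(f)+\En_0(f)^2\quad\text{if }|f|\le1 .
\]
\end{lem}
\begin{proof}
Write an exterior form as $\Phi=\Phi_0+\delta_z\wedge\Phi_1$, where $\Phi_0$ and $\Phi_1$ do not involve $\delta_z$. Then
\[
W\Phi=\Phi_0+w\,s\wedge\Phi_1+c\,\delta_z\wedge\Phi_1 .
\]
By $\E w=0$ and \eqref{e:norm},
\[
\E\|W\Phi\|^2=\|\Phi\|^2-\E|w|^2\big(m_z\|\Phi_1\|^2-\|s\wedge\Phi_1\|^2\big).
\]
The bracket is nonnegative. Regard $K^f$ as a two-form, whose squared norm is $\En(f)$. For it $\Phi_1=((f_z-f_x)s_x)_x$, and the bracket equals $|\langle s,\Phi_1\rangle|^2=|Y_z(f)|^2$. This proves the identity.

Applied to the four-form $\frac12K^f\wedge K^f$, the same formula shows that its squared norm $\mathcal Q$ is a supermartingale. The nonzero singular values $\sigma_i$ of an antisymmetric matrix come in pairs. Counting each pair once, its normal form under unitary congruence gives
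\[
\En(f)=\sum_i\sigma_i^2,\qquad \mathcal Q=\sum_{i<j}\sigma_i^2\sigma_j^2 .
\]
If $|f|\le1$, then $\sigma_i\le2$. Hence $2\mathcal Q\le\En(f)^2\le4\En(f)+2\mathcal Q$. All these quantities are bounded, so optional stopping finishes the proof.
\end{proof}

\section{Two operations on ports}\label{s:ops}

Fix a real $1$-Lipschitz function $u$. Put $K=K^u$ and
\[
M=S^*K=S^*uS-u,\qquad e_z=\sum_xP_{zx}(u_x-u_z)^2 .
\]
The matrix $M$ is Hermitian and $M_{zz}=Y_z(u)$. The $z$-th columns of $K$ and of $M$ both have norm $\sqrt{e_z}$, and $\sum_ze_z=2\En(u)$. By \eqref{e:psi}, a step at $z$ gives $M'=\overline WMW^T$. That is,
\begin{equation}\label{e:M}
M'_{xy}=M_{xy}+wM_{xz}S_{yz}+\bar w\bar S_{xz}M_{zy}+|w|^2\bar S_{xz}S_{yz}M_{zz}\qquad(x,y\ne z).
\end{equation}

For $k>0$ let $g_k(s)=s^2-k^{-2}|e^{iks}-1|^2\ge0$. The energy in long jumps is measured by the \emph{tail}
\[
\Ta_k=\En(u)-k^{-2}\En(e^{iku})=\tfrac12\sum_{x,y}P_{xy}\,g_k(u_x-u_y).
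\]
We have $g_k(s)\ge\frac34s^2$ for $|s|\ge4/k$. Also $g_k(s)\le\min\{s^2,k^2s^4\}\le k(s^2+s^4)$. So $\Ta_k\le Ck|\Lambda|$ in the initial state, by lemma \ref{l:init}.

\begin{lem}\label{l:cost}
In one step at $z$, we have $\E\Ta_k'-\Ta_k\le k\,\E|w|^2\,m_z^{1/2}e_z^{3/2}$.
\end{lem}
\begin{proof}
Put $\alpha=|Y_z(e^{iku})|/k$ and $\beta=|Y_z(u)|$. By lemma \ref{l:super} the left side is $\E|w|^2(\alpha^2-\beta^2)$. Taylor's formula gives $\alpha-\beta\le ke_z/2$. The Cauchy--Schwarz inequality gives $\alpha,\beta\le\sqrt{m_ze_z}$.
\end{proof}

The first operation removes ports of small local energy. Simply closing such a port could join two long jumps. We therefore stop its Brownian motion early when it comes close to a resonance.

\begin{lem}[thinning]\label{l:thin}
Let $\ell>0$ and let $z$ be a port with $e_z<\ell^2$. There is a step that closes $z$ with probability at least $\frac12$ and satisfies $\E\Ta_k'-\Ta_k\le2k\ell^3$ for all $k>0$.
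\end{lem}
\begin{proof}
Write $m=m_z$ and $e=e_z$. If $e\le2\ell^2m$, close $z$. For $m>0$ we then have $\E|w|^2=1/m$ by \eqref{e:norm}, and the bound of lemma \ref{l:cost} is $ke\sqrt{e/m}\le2k\ell^3$.

Otherwise put $p=2\ell^2m/e$, so that $2m<p<1$. Run the motion until $m_z'$ equals $0$ or $p$. By \eqref{e:norm},
\[
1-m_z'=|\bar S_{zz}-mw|^2 .
\]
Here $\bar S_{zz}-mw$ is a conformal Brownian motion in the unit disc, and the logarithm of its modulus is a bounded martingale up to our stopping time. So the value $p$ is reached with probability
\[
\frac{\log(1-m)}{\log(1-p)}\in\Big[\frac{m(1-p)}{p},\frac mp\Big].
\]
This is at most $\frac12$, and with the remaining probability $z$ is closed. Moreover $\E m_z'\ge m(1-p)$. Thus $m\E|w|^2=1-\E|c|^2\le p$. Lemma \ref{l:cost} gives the bound $kp\,m^{-1/2}e^{3/2}=2k\ell^2\sqrt{me}\le2k\ell^3$.
\end{proof}

The second operation turns an interference loop into a loss of energy. A \emph{small step} runs until $|\omega|=\frac12$. It closes no port. Since $\omega$ is then uniform on this circle,
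\begin{equation}\label{e:small}
|w|\le1,\qquad\E w=\E w^2=0,\qquad\E|w|^2\ge\tfrac14 .
\end{equation}

\begin{lem}[interference]\label{l:gain}
Let $x,y,z$ be ports with $y\ne z$ and $e_x,e_y,e_z\le\lambda^2$. Put $\Theta=|S_{xy}S_{yz}M_{xz}|$. There is a sequence of at most three small steps that lowers the expectation of $\En(u)$ by at least $\Theta^2/2304$. It raises the expectation of $\Ta_k$ by at most $Ck\lambda^3$.
\end{lem}
\begin{proof}
All steps will be made at $x$, $y$ or $z$. In a small step $|c|^2\le3$ and $\|W\|\le2$. By \eqref{e:step}, the largest of $\sqrt{e_x},\sqrt{e_y},\sqrt{e_z}$ grows by a factor at most $4$. So lemma \ref{l:cost} gives the claim on $\Ta_k$. For the energy we prove three statements.

(i) A small step at a port $z$ lowers the expected energy by at least $M_{zz}^2/4$. This is lemma \ref{l:super}.

(ii) For distinct ports $y,z$, small steps at $z$ and then at $y$ lower it by at least $|S_{yz}M_{yz}|^2/16$. Indeed, after the first step \eqref{e:M} gives
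\[
M'_{yy}=M_{yy}+2\re(wS_{yz}M_{yz})+|w|^2P_{yz}M_{zz}.
\]
By \eqref{e:small}, $(\E (M'_{yy})^2)^{1/2}+|M_{zz}|\ge|S_{yz}M_{yz}|/\sqrt2$. By (i), the total loss is at least $\frac14(M_{zz}^2+\E (M'_{yy})^2)$, and (ii) follows.

(iii) For distinct ports $x,y,z$, a small step at $x$ gives
\begin{equation}\label{e:three}
(\E|S'_{yz}M'_{yz}|^2)^{1/2}\ge\tfrac12\Theta-|S_{xy}M_{xy}|-|S_{xz}M_{xz}|-|M_{xx}| .
\end{equation}
To see this, expand
\[
S'_{yz}M'_{yz}=(S_{yz}+wS_{yx}S_{xz})\big(M_{yz}+wM_{yx}S_{zx}+\bar w\bar S_{yx}M_{xz}+|w|^2\bar S_{yx}S_{zx}M_{xx}\big).
\]
The contribution of the last summand is at most $|M_{xx}|$, because $|S'_{yz}|\le1$. Among the remaining terms, those with $w^2$ and $|w|^2$ are at most $|S_{xy}M_{xy}|$ and $|S_{xz}M_{xz}|$. What is left is a combination of the orthogonal random variables $1$, $w$ and $\bar w$. The coefficient of $\bar w$ has modulus $\Theta$. This proves \eqref{e:three}.

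If $x=z$ use (i), and if $x=y$ use (ii). Now let the three ports be distinct. If one of the subtracted terms in \eqref{e:three} is at least $\Theta/12$, use (i) or (ii) for that term. Otherwise the left side of \eqref{e:three} is at least $\Theta/4$. In that case make the step at $x$ and then use (ii) for $y,z$.
\end{proof}

\section{Multiscale analysis}\label{s:msa}

Fix a site $o$ and let $X_r=\{x:\rho(o,x)=r\}$. Restrict the system to the annulus $\{N<\rho(o,\cdot)\le4N\}$. We call the sites in $X_{N+1}\cup X_{4N}$ \emph{terminals}. Consider the state with $\zeta=-i$ at the terminals and $\zeta=\xi$ elsewhere. The \emph{conductance} of the annulus is
\[
\tau_N^2=\sum_{x\in X_{N+1},\,y\in X_{4N}}P_{xy}.
\]

\begin{thm}\label{t:cond}
For each $\delta>0$ there is $N_1=N_1(\theta,t,\delta)$ with the following property. For all $N\ge N_1$, all $(\theta,t,4N)$-systems and all $o$, we have $\E\,\tau_N^{1/2}\le\delta$.
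\end{thm}

The rest of this section proves the theorem. Let $\Lambda$ now be the annulus, so that $|\Lambda|\le CN^2$. Balls and neighborhoods are taken inside $\Lambda$. Set
\[
u=\min\{3N,\max\{2N,\rho(o,\cdot)\}\},\qquad\mathcal R=\{x:2N<u_x<3N\}.
\]
Then $\En_0(u)\le CN^2$. When only the terminals are ports, $\En(u)=N^2\tau_N^2$.

We use parameters $D\ge1$, $16\le A_1\le A_2$ and $\ep>0$, where $A_1,A_2$ are powers of two. They are chosen in step \ref{st:4}, independently of $N$. The constants $C$ do not depend on them. We always take $N$ large in terms of these parameters and of $\theta,t$.

Start from the initial state. For $j=0,\dots,J-1$, where $J=\lfloor\frac12\log_2N\rfloor$, put $\ell=2^j$ and carry out \emph{stage $j$}:
\begin{enumerate}
\item[(a)] While some non-terminal port has $e_z<\ell^2$, apply lemma \ref{l:thin} to it. Let $Z$ be the set of non-terminal ports left at the end.
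\item[(b)] Call a triple $x,y,z\in Z$ with $y\ne z$ \emph{usable} if
\[
e_x,e_y,e_z\le A_2\ell^2\qquad\text{and}\qquad|S_{xy}S_{yz}M_{xz}|\ge\ep\ell .
\]
While a usable triple exists, apply lemma \ref{l:gain} to it, but at most $q=\lfloor A_2^{-3/2}N^2/\ell^2\rfloor$ times. The stage is \emph{saturated} if $q$ applications are made.
\end{enumerate}
Choices between ports or triples follow a fixed order. After the last stage, close all non-terminal ports. The result is the state that defines $\tau_N$.

\begin{step}\label{st:1}
\emph{The procedure ends almost surely. In stage $j$ we have $\E|Z|\le CN^2/\ell^2$. At the end of (a) and at the end of (b),}
\begin{equation}\label{e:tail}
\E\,\Ta_k\le Ck\ell N^2\qquad\text{for all }k>0 .
\end{equation}
\end{step}
\begin{proof}
Each thinning step closes a port with probability at least $\frac12$. So the expected number of steps in (a) is at most twice the expected number of non-terminal ports at its start. At the end of (a) we have $\ell^2|Z|\le2\En(u)$, and lemma \ref{l:super} gives the bound on $\E|Z|$.

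Using this bound for the preceding stage, or $|\Lambda|\le CN^2$ if $j=0$, part (a) makes at most $CN^2/\ell^2$ steps in expectation. Each raises the expected tail by at most $2k\ell^3$. Part (b) raises it by at most $q\,CkA_2^{3/2}\ell^3\le Ck\ell N^2$. Sum over the dyadic scales up to $\ell$ and add the initial value.
\end{proof}

\begin{step}\label{st:2}
\emph{For $A\in\{A_1,A_2\}$ let}
\[
F_{A,j}=\{y:|B(y,8A2^j)|>A\,|B(y,A2^{j-1})|\}.
\]
\emph{There is a deterministic $j$ such that, for both values of $A$,}
\begin{equation}\label{e:scale}
|F_{A,j}|\le\frac{CN^2}{\log A},\qquad\PP(\text{stage $j$ is saturated})\le\frac{CA_2^{3/2}}{\ep^2J}.
\end{equation}
\end{step}
\begin{proof}
For each $y$, telescoping gives
\[
\sum_j\log\frac{|B(y,8A2^j)|}{|B(y,A2^{j-1})|}\le4\log|\Lambda|\le CJ .
\]
Hence $\sum_j|F_{A,j}|\le CJN^2/\log A$.

By lemma \ref{l:gain}, the expected loss of $\En(u)$ in stage $j$ is at least $q\ep^2\ell^2/2304$ times the probability of saturation. Here $q\ell^2\ge\frac12A_2^{-3/2}N^2$. The expected losses of all stages add up to at most $\En_0(u)\le CN^2$. So the probabilities of saturation add up to at most $CA_2^{3/2}/\ep^2$.

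By Markov's inequality, with $C$ large each of the three required bounds fails for at most a quarter of the indices $j$.
\end{proof}

Fix this $j$. The next step is where quadratic growth at the scale $\ell$ enters.

\begin{step}\label{st:3}
\emph{Let $A\in\{A_1,A_2\}$. At the end of stage $j$ there are sets $\Nb_A(y)\subset Z$, for $y\in Z$, with the following properties. Each has at most $A^4$ elements. If $x\in\Nb_A(y)$, then $e_x,e_y\le A\ell^2$. Finally, $\beta_A(y):=\sum_{x\notin\Nb_A(y)}P_{yx}$ satisfies}
\begin{equation}\label{e:conc}
\E\sum_{y\in Z\cap\mathcal R}\beta_A(y)\le\frac{CN^2}{\ell^2\log A}.
\end{equation}
\end{step}
\begin{proof}
Put $R=A\ell$ and $k=1/R$. Call $z\in Z$ \emph{regular} if $\sum_xP_{zx}g_k(u_x-u_z)\le\ell^2/2$ at the end of (a). Let $n(U)$ be the number of regular ports in $U$. Call a site $y$ \emph{doubling} if $|B(y,6R)|\le A|B(y,R)|$. Let $Z_A$ consist of those $z\in Z$ which
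\begin{enumerate}
\item are regular,
\item satisfy $e_z\le A\ell^2$ at the end of (b),
\item are doubling,
\item satisfy $n(B(z,3R))\le A^4$.
\end{enumerate}
We claim that
\begin{equation}\label{e:bad}
\E|Z\setminus Z_A|\le\frac{CN^2}{\ell^2\log A}.
\end{equation}
Condition 1 fails for at most $4\Ta_k/\ell^2$ ports, and condition 2 for at most $2\En(u)/(A\ell^2)$ ports. By \eqref{e:tail} and lemma \ref{l:super}, both numbers have expectation at most $CN^2/(A\ell^2)$.

For the other two conditions we count regular ports locally. Given $U\subset\Lambda$, let
\[
\varphi_U=\big(1-4\rho(\cdot,U)/R\big)_+\,e^{iku}.
\]
Lemma \ref{l:init} gives $\En_0(\varphi_U)\le C|U^{R/2}|/R^2$. For $0\le\chi\le1$ one has $|1-e^{i\alpha}|\le2|1-\chi e^{i\alpha}|$. A regular $z\in U$ has $e_z\ge\ell^2$ at the end of (a). At that time, therefore,
\[
\frac{\ell^2}2\le R^2\sum_xP_{zx}|e^{iku_x}-e^{iku_z}|^2\le4R^2\sum_xP_{zx}|\varphi_U(x)-\varphi_U(z)|^2 .
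\]
Summing over $z$ gives
\begin{equation}\label{e:count}
n(U)\le16A^2\,\En(\varphi_U).
\end{equation}
Let $U$ be the deterministic set of sites that are not doubling. Then $U^{R/2}\subset F_{A,j}$. By \eqref{e:count} and \eqref{e:scale}, $\E\,n(U)\le CN^2/(\ell^2\log A)$. This deals with condition 3.

Next take $U=B(v,4R)$. By quadratic growth, $\En_0(\varphi_U)\le C|B(v,5R)|/R^2\le C$. The second moment bound in lemma \ref{l:super} and \eqref{e:count} give
\[
\E\,n(B(v,4R))^2\le CA^2\,|B(v,5R)|/\ell^2 .
\]
We divide by $|B(v,5R)|$ and sum over $v\in\Lambda$. For a doubling site $y$,
\begin{equation}\label{e:weight}
\sum_{v\in B(y,R)}\frac1{|B(v,5R)|}\ge\frac{|B(y,R)|}{|B(y,6R)|}\ge\frac1A .
\end{equation}
Also $B(y,3R)\subset B(v,4R)$ for $v\in B(y,R)$. Hence
\[
\E\sum_{y\text{ regular and doubling}}n(B(y,3R))\le CA^3N^2/\ell^2 .
\]
So the expected number of such $y$ violating condition 4 is at most $CN^2/(A\ell^2)$. This proves \eqref{e:bad}.

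We also need to bound the probability of jumps that are long in the distance $\rho$. Let $\chi_v=\min\{1,(2-\rho(v,\cdot)/R)_+\}$. At the end of (b),
\[
\sum_{y\in B(v,R)}\ \sum_{x:\rho(x,y)>3R}P_{yx}\le\En(\chi_v),\qquad\E\,\En(\chi_v)\le C|B(v,5R)|/R^2 .
\]
Dividing by $|B(v,5R)|$, summing over $v$ and using \eqref{e:weight}, we get
\begin{equation}\label{e:far}
\E\sum_{y\text{ doubling}}\ \sum_{x:\rho(x,y)>3R}P_{yx}\le\frac{CAN^2}{R^2}=\frac{CN^2}{A\ell^2}.
\end{equation}

Define $\Nb_A(y)=Z_A\cap B(y,3R)$ for $y\in Z_A$, and $\Nb_A(y)=\varnothing$ otherwise. The first two properties hold by conditions 1, 2 and 4. Since $3R<N$, no terminal lies within $3R$ of $\mathcal R$. Closed sites receive no probability from other sites.

Thus the sum in \eqref{e:conc} has three contributions. Ports $y\notin Z_A$ contribute at most $|Z\setminus Z_A|$. Jumps into $Z\setminus Z_A$ contribute at most $|Z\setminus Z_A|$, because $P$ is doubly stochastic. The remaining jumps are counted in \eqref{e:far}. Together with \eqref{e:bad} this proves \eqref{e:conc}.
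\end{proof}

\begin{step}\label{st:4}
\emph{At the end of stage $j$,}
\begin{equation}\label{e:final}
\E\big[\En(u);\text{ not saturated}\big]\le CN^2\Big(\frac1D+\frac{D^2}{\log A_1}+\frac{DA_1^{9/2}}{\sqrt{\log A_2}}+DA_1^4A_2^4\ep\Big).
\end{equation}
\end{step}
\begin{proof}
Write $\Nb_i$ and $\beta_i$ for $\Nb_{A_i}$ and $\beta_{A_i}$. Pairs with $|u_y-u_z|>D\ell$ contribute at most $\frac43\Ta_{4/(D\ell)}$ to $\En(u)$. A pair with $0<|u_y-u_z|\le D\ell<N$ has an end point in $\mathcal R$. Therefore
\begin{equation}\label{e:split}
\En(u)\le\tfrac43\Ta_{4/(D\ell)}+D^2\ell^2\sum_{y\in Z\cap\mathcal R}\beta_1(y)
+\sum_{y\in Z\cap\mathcal R}\ \sum_{\substack{z\in\Nb_1(y)\\0<|u_y-u_z|\le D\ell}}|K_{yz}|^2 .
\end{equation}
For a pair in the last sum we use $K_{yz}=(u_y-u_z)S_{yz}$ in one factor and $K=SM$ in the other:
\[
|K_{yz}|^2\le D\ell\sum_x|S_{xy}S_{yz}M_{xz}| .
\]
If the stage is not saturated, no usable triple is left. So each term with $x\in\Nb_2(y)$ is less than $\ep\ell$. By the Cauchy--Schwarz inequality, the other terms add up to at most $\sqrt{\beta_2(y)e_z}\le\ell\sqrt{A_1\beta_2(y)}$. The last sum in \eqref{e:split} is therefore at most
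\[
DA_1^4\ell^2\Big(A_2^4\ep|Z|+\sqrt{A_1}\sum_{y\in Z\cap\mathcal R}\sqrt{\beta_2(y)}\Big).
\]
Take expectations, apply the Cauchy--Schwarz inequality to the sum over $y$, and use steps \ref{st:1} and \ref{st:3}.
\end{proof}

Given $\delta'>0$, choose $D$, then $A_1$, then $A_2$ and then $\ep$ so that the right side of \eqref{e:final} is at most $\delta'N^2$. The energy remains a supermartingale after stage $j$. Hence $\E[\tau_N^2;\text{ not saturated}]\le\delta'$, and also $\E\tau_N^2\le C$. H\"older's inequality and \eqref{e:scale} give
\[
\E\,\tau_N^{1/2}\le(\delta')^{1/4}+C\Big(\frac{A_2^{3/2}}{\ep^2J}\Big)^{3/4}.
\]
Since $J\to\infty$ as $N\to\infty$, theorem \ref{t:cond} follows.\hfill$\square$

\section{Decay of the resolvent}\label{s:res}

Without doubling, we cannot cover a sphere by boundedly many balls of comparable radius. So we put concentric annuli in series. This needs a bound for joining two systems that is independent of the number of sites in the junction. In the next two lemmas the $\xi_x$ still have density $c_1$.

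\begin{lem}\label{l:join}
Let $\xi=(\xi_x)_{x\in X}$ with $X$ finite, and let $\phi,\psi$ be deterministic vectors.
\begin{enumerate}
\item Let $F$ be a rational matrix function of $\xi$, holomorphic with $\re F\ge0$ where all $\im\xi_x<0$. Then
\[
\E|\langle\phi,F(\xi)\psi\rangle|^{1/2}\le C\big(\|F(-i,\dots,-i)\|\,|\phi|\,|\psi|\big)^{1/2}.
\]
\item Let $h_0$ be a deterministic invertible matrix on a set containing $X$, with $-\im h_0\ge1_X$ and inverse $G_0$. Let $\Delta=h_1+\xi+i$ on $X$, where $h_1$ is real symmetric and $\|h_1\|\le\theta t$. Then, almost surely,
\[
(h_0+\Delta)^{-1}=G_0-G_0TG_0,\qquad T=(\Delta^{-1}+G_0|_X)^{-1},
\]
and $\E|\langle\phi,T\psi\rangle|^{1/2}\le C(|\phi||\psi|)^{1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
1. By polarization it suffices to treat a scalar $F$. Then $\re\sqrt F\ge|F|^{1/2}/\sqrt2$, and $\re\sqrt F$ is nonnegative and harmonic in each variable. By Poisson's formula and Fatou's lemma, its expectation is at most its value at $(-i,\dots,-i)$.

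2. The formula is the resolvent identity. Since $\im G_0\ge G_0^*1_XG_0$, the matrix $S_0=1+2iG_0|_X$ is a contraction. Put $\Omega=(h_1+\xi+i)(h_1+\xi-i)^{-1}$. Then $\Delta^{-1}=(1-\Omega^{-1})/2i$, and so
\[
T=-2i(1-\Omega S_0)^{-1}\Omega .
\]
Thus $T/(-2i)$ is the upper right block of
\[
F=\begin{pmatrix}1&-\Omega\\-S_0&1\end{pmatrix}^{-1}.
\]
Where all $\im\xi_x<0$, the matrix $\Omega$ is a strict contraction. So $F$ is holomorphic there and $\re F\ge0$. At $\xi\equiv-i$ we have $\|\Omega\|^2\le\theta^2t^2/(\theta^2t^2+4)$, hence $\|F\|\le C$. Apply part 1.
\end{proof}

For $U\subset\Lambda$ write $G_U=(h|_U+\xi)^{-1}$. This inverse exists almost surely, since the determinant is a nonzero polynomial in $\xi$.

\begin{lem}\label{l:power}
For each $p>0$ there are arbitrarily large $L$, depending only on $\theta,t,p$, such that every $(\theta,t,L)$-system satisfies
\[
\E|G_{B(o,L)}(o,y)|^{1/2}\le L^{-p}\qquad\text{whenever }\rho(o,y)=L .
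\]
\end{lem}
\begin{proof}
Let $\hat G_r$ be the inverse of $h+\zeta$ on $B(o,r)$, with $\zeta=-i$ on $X_r$ and $\zeta=\xi$ elsewhere. Let $\alpha(r)=\E|\hat G_r(o,X_r)|^{1/2}$, where $|\cdot|$ is the Euclidean norm of the row. We have $|\hat G_r(o,X_r)|^2=\im\hat G_r(o,o)$. Also $\hat G_r(o,o)=(\xi_o-\Sigma)^{-1}$ with $\Sigma$ independent of $\xi_o$. So $\alpha(r)\le C$.

Let $\check G$ be the inverse matrix for the annulus $\{r<\rho(o,\cdot)\le4r\}$, in the state that defines $\tau_r$. Apply lemma \ref{l:join} to $G_0=\hat G_r\oplus\check G$, with $X=X_r\cup X_{r+1}$ and with $h_1$ the entries of $h$ between these two spheres. It gives
\[
\hat G_{4r}(o,X_{4r})=-\hat G_r(o,X_r)\,T_{X_r,X_{r+1}}\,\check G(X_{r+1},X_{4r}).
\]
The two outer factors are independent of each other and of the variables on $X$. The last factor has Hilbert--Schmidt norm $\tau_r/2$.

Multiply on the right by an independent standard complex Gaussian vector $g$. For a row $v$ we have $\E_g|vg|^{1/2}=c|v|^{1/2}$ with an absolute constant $c$. For a matrix $A$ we have $\E_g|Ag|^{1/2}\le\|A\|_\HS^{1/2}$. Averaging first over the variables on $X$ therefore yields
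\[
\alpha(4r)\le C\,\alpha(r)\,\E\tau_r^{1/2}.
\]
By theorem \ref{t:cond} there is $N_1$ with $\alpha(4r)\le4^{-p-1}\alpha(r)$ for $N_1\le r\le L/4$. For $L=4^nN_1$ we get $\alpha(L)\le C4^{-n(p+1)}$.

Finally apply lemma \ref{l:join} with $G_0=\hat G_L$, $X=X_L$ and $h_1=0$. This gives
\[
G_{B(o,L)}(o,y)=\hat G_L(o,X_L)\,T\delta_y/(\xi_y+i).
\]
So the expectation in the lemma is at most $C\alpha(L)$. This is at most $L^{-p}$ for large $n$.
\end{proof}

\begin{thm}\label{t:fm}
Given $\theta,t,c_\varrho,\gamma$, there are $N_0$, $\ep_0>0$ and $C$ with the following property. Define $\mu>0$ by $e^{\mu N_0}=(\theta N_0^2)^{100}$. Under assumption \ref{a:pot}, every $(\theta,t,N_0)$-system satisfies
\[
\E|G_\Lambda(x,y)|^{1/4}\le Ce^{-\mu\rho(x,y)}\qquad(x,y\in\Lambda).
\]
\end{thm}
\begin{proof}
Constants $C_1$ depend only on $\theta,t,c_\varrho,\gamma$. Condition on all variables except $\xi_x,\xi_y$, and take the Schur complement onto $\{x,y\}$. Since $p_x\le\pi c_\varrho c_1$, part 1 of lemma \ref{l:join} with $F=-iG_\Lambda$ gives the conditional bound
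\begin{equation}\label{e:apriori}
\E_{\xi_x,\xi_y}|G_\Lambda(x,y)|^{1/2}\le C_1 .
\end{equation}

Take a large $L$ from lemma \ref{l:power}, for the parameters $\theta$, $t/\gamma$ and $p=500$. Put $N_0=L+2$ and $\kappa=\theta N_0^2$. Let $U=B(x,L)$ and $\rho(x,x')=L$.

Suppose first that the laws are exactly $\nu_z*c_\gamma$. Condition on the summands with laws $\nu_z$ and absorb them in the diagonal of $h$. After division by $\gamma$, lemma \ref{l:power} gives $\E|G_U(x,x')|^{1/4}\le C_1L^{-250}$. In general, the variables on $U$ can be coupled with such variables so that they differ with probability at most $\kappa\ep_0$. By \eqref{e:apriori} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:start}
\E|G_U(x,x')|^{1/4}\le C_1\big(L^{-250}+\sqrt{\kappa\ep_0}\big).
\end{equation}

Let $\rho(x,y)\ge N_0$ and $O=\Lambda\setminus B(x,L+1)$. Two applications of the resolvent identity give
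\[
G_\Lambda(x,y)=\sum G_U(x,x_1)\,h_{x_1x_2}\,G_\Lambda(x_2,x_3)\,h_{x_3x_4}\,G_O(x_4,y).
\]
Here $x_1,x_2,x_3,x_4$ have distances $L,L+1,L+1,L+2$ from $x$. The two outer resolvents are independent of each other and of $\xi_{x_2},\xi_{x_3}$.

Let $\psi(n)$ be the supremum of $\E|G_\Lambda(x,y)|^{1/4}$ over all $(\theta,t,N_0)$-systems, all admissible laws and all pairs at distance at least $n$. It is bounded by \eqref{e:apriori}. Using \eqref{e:apriori} for the middle factor and \eqref{e:start} for the first, we find
\[
\psi(n)\le C_1\kappa^4\big(L^{-250}+\sqrt{\kappa\ep_0}\big)\,\psi(n-N_0)\qquad(n\ge N_0).
\]
Choose $L$ large and then $\ep_0$ small, so that the prefactor is at most $\kappa^{-100}$. Iteration proves the theorem.
\end{proof}

In a connected graph, a ball of radius $n+N_0$ is covered by the balls of radius $N_0$ around the points of the ball of radius $n$. So in both of our models, at all distances,
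\begin{equation}\label{e:growth}
|B(x,n)|\le\kappa^{\lceil n/N_0\rceil}\le\kappa\,e^{\mu n/100}.
\end{equation}

\section{Spectral and dynamical localization}\label{s:loc}

Let $H_\Lambda$ be either a matrix $h+\xi$ or the compact quantum graph operator of section \ref{s:red}. Let $G(x,y;z)$ be its resolvent kernel, and let $\Pi_E(x,y)$ be the kernel of its eigenprojection at $E$. The next lemma is a standard form of spectral averaging; compare \cite{AW}.

\begin{lem}\label{l:corr}
Under assumption \ref{a:pot}, for $x,y\in\Lambda$ and any bounded interval $I$,
\[
\E\sum_{E\in I}|\Pi_E(x,y)|\le C(c_\varrho)\int_I\E|G(x,y;E)|^{1/4}\,dE .
\]
\end{lem}
\begin{proof}
By Cramer's rule and \eqref{e:krein}, the meromorphic functions
\[
\Sigma(z)=\xi_x-\frac1{G(x,x;z)},\qquad F(z)=\frac{G(x,y;z)}{G(x,x;z)}
\]
do not depend on $\xi_x$. The eigenvalues with $\Pi_E(x,x)>0$ are the solutions of $\Sigma(E)=\xi_x$. At such an eigenvalue, $\Pi_E(x,x)=1/\Sigma'(E)$ and $\Pi_E(x,y)=\Pi_E(x,x)F(E)$.

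By symmetry it suffices to sum over eigenvalues with $\Pi_E(y,y)\le\Pi_E(x,x)$. For these $|F(E)|\le1$, so $|\Pi_E(x,y)|\le|F(E)|^{1/4}/\Sigma'(E)$. The substitution $\xi_x=\Sigma(E)$ bounds the $\xi_x$-average of the sum by
\[
\int_Ip_x(\Sigma(E))\,|F(E)|^{1/4}\,dE .
\]
Since $\PP(|\xi_x|\le4c_\varrho)\ge\frac12$, we have $p_x(s)\le C(c_\varrho)\,\E|\xi_x-s|^{-1/4}$ for all real $s$. It remains to note that $G(x,y;E)=F(E)/(\xi_x-\Sigma(E))$.
\end{proof}

We can now prove the main results. Let $d$ denote combinatorial distance. The distance of two edges is the least distance between their end points. The suprema below run over Borel functions $g$, and so include $g(E)=e^{-isE}1_I(E)$ for all times $s$.

\begin{thm}\label{thm:qg}
Fix a bounded open interval $I$, the numbers $l_-,l_+,c_{\rm p},a,b,c_\varrho,\gamma$, and a bound on $\|\V\|_\infty$. There are $r_0<\infty$ and $\ep_0,\mu',C>0$ such that the following holds for every metric graph with \eqref{geom}, all real vertex conditions, and all impurities satisfying assumptions \ref{a:pot} and \ref{a:cut}. For all edges $e,e'$,
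\begin{equation}\label{e:dyn}
\E\sup_{|g|\le1_I}\|1_e\,g(H)\,1_{e'}\|\le Ce^{-\mu'd(e,e')} .
\end{equation}
Almost surely, the spectral subspace of $H$ for $I$ has an orthonormal basis of eigenfunctions $\psi$ for which $\|1_e\psi\|$ decays exponentially.
\end{thm}
\begin{proof}
Take $\theta,t$ from section \ref{s:red} and $N_0,\ep_0,\mu$ from theorem \ref{t:fm}. Put $r_0=(N_0+1)l_+$. Let $\Lambda$ contain the stars at the ends of $e$ and $e'$.

A solution of the eigenvalue equation on $e$ with $E\in I$ is determined by its values at the two ends of $J_e$. Its Cauchy data there are bounded by a constant times these values. Continuing it along $e$ across an impurity $x$ costs a factor $C(1+|\xi_x|)$. So its $L^2(e)$-norm is at most $\Xi_e$ times the sum of the moduli of the two values, where $\Xi_e=C\prod_{x\in\X\cap\bar e}(1+|\xi_x|)$. Consequently
\[
\sup_{|g|\le1_I}\|1_eg(H_\Lambda)1_{e'}\|\le\min\{1,\Xi_e\Xi_{e'}Q\},\qquad Q=\sum_{\substack{x\in\partial J_e\\y\in\partial J_{e'}}}\ \sum_{E\in I}|\Pi_E(x,y)| .
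\]
Lemma \ref{l:corr}, \eqref{e:krein} and theorem \ref{t:fm} give $\E Q\le Ce^{-\mu d(e,e')}$. Moreover $\E(\Xi_e\Xi_{e'})^{1/3}\le C$. Use $\min\{1,s\}\le s^{1/4}$ and H\"older's inequality. This proves \eqref{e:dyn} for $H_\Lambda$, with $\mu'=\mu/4$.

Compactly supported functions form a core for $H$. To see this, use cut-off functions that are constant on the stars and vary only inside the segments $J_e$. Hence $H_\Lambda$, extended by zero, converges to $H$ in the strong resolvent sense as $\Lambda$ exhausts $\X$. The supremum in \eqref{e:dyn} is unchanged if $g$ is restricted to continuous functions with compact support in $I$. So it is lower semicontinuous under this limit, and Fatou's lemma gives \eqref{e:dyn}.

By \eqref{e:dyn} and \eqref{e:growth}, almost surely, for every $e'$,
\begin{equation}\label{e:sum}
\sum_ee^{\mu d(e,e')/8}\sup_{|g|\le1_I}\|1_eg(H)1_{e'}\|<\infty .
\end{equation}
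Let $\phi$ have compact support. By \eqref{e:sum}, the orbit $e^{-isH}1_I(H)\phi$ is uniformly small outside large compact sets. It is also bounded in $W^{2,2}$. By Rellich's theorem it is precompact, so $1_I(H)\phi$ lies in the point spectral subspace. Thus the spectrum in $I$ is pure point.

Taking $g=1_{\{E\}}$ in \eqref{e:sum} shows that $1_{\{E\}}(H)\phi$ decays exponentially. These vectors are dense in the eigenspace of $E$. The Gram--Schmidt procedure turns a countable dense family of them into the required basis.
\end{proof}

\begin{cor}[all energies]\label{cor:all}
Let $\Gamma$ have uniform polynomial growth of degree two, and let the vertex conditions be real. Fix $a_0\le l_-/4$ with $\pi^2/a_0^2>2\|\V\|_\infty$. In the middle half of each edge place three impurities, with consecutive spacings $a_0$ and $a_0/\sqrt2$. Let the $\xi_x$ be independent with law $\nu*c_\gamma$, where $\nu$ has compact support and $\gamma>0$ is arbitrary.

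Then, almost surely, $L^2(\Gamma)$ has an orthonormal basis of exponentially decaying eigenfunctions of $H$. The bound \eqref{e:dyn} holds for every bounded interval $I$.
\end{cor}
\begin{proof}
The Dirichlet spectra of the two segments on an edge lie within $\|\V\|_\infty$ of the sets $\{\pi^2n^2/a_0^2\}$ and $\{2\pi^2n^2/a_0^2\}$, where $n\ge1$. Since $n^2\ne2n'^2$, these sets have distance at least $\pi^2/a_0^2$ from each other. So every energy has a neighborhood in which assumption \ref{a:cut} holds, for one of the two choices of segment. Assumption \ref{a:pot} holds for every $\ep_0$. Apply theorem \ref{thm:qg} to a locally finite cover of $\R$ by such neighborhoods.
\end{proof}

\begin{thm}\label{thm:graph}
Given $\theta,t,c_\varrho,\gamma$, there are $N_0$ and $\ep_0,\mu,C>0$ with the following property. Let a connected combinatorial graph satisfy $|B(x,r)|\le\theta r^2$ for all $x$ and $1\le r\le N_0$. Let $h$ be real symmetric, with arbitrary diagonal and with off-diagonal entries supported on the edges and bounded by $t$. Let $H=h+\xi$ with $\xi$ as in assumption \ref{a:pot}. Then for every bounded open interval $I$,
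\[
\E\sup_{|g|\le1_I}|\langle\delta_x,g(H)\delta_y\rangle|\le C|I|\,e^{-\mu d(x,y)} .
\]
Almost surely, $H$ has an orthonormal basis of exponentially decaying eigenfunctions.
\end{thm}
\begin{proof}
For every real $E$, the finite restrictions of $h-E$ are $(\theta,t,N_0)$-systems. Theorem \ref{t:fm} and lemma \ref{l:corr} give the bound in finite volume. Finitely supported vectors form a core, because $H$ is a bounded perturbation of a multiplication operator. The passage to infinite volume and the spectral conclusions are as in theorem \ref{thm:qg}.
\end{proof}

\section{Explanations and examples}

\begin{exa}[geometry]
Theorem \ref{thm:graph} applies, for every $\gamma>0$, to every connected subgraph of $\Z^2\times F$ with $F$ a finite graph. It also applies to every graph whose vertices form a uniformly discrete subset of $\R^2$ and whose edges have bounded length. This includes Penrose tilings, amorphous networks, and networks with crossing edges. A graph of quadratic growth need not be doubling, as the comb shows, and no embedding in the plane is used.
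\end{exa}

\begin{exa}[potentials and vertex couplings]
The constants in theorem \ref{thm:qg} depend on $\V$ only through $\|\V\|_\infty$ and $b$. So $\V$ in corollary \ref{cor:all} may be the alloy-type potential of \cite{Sch}, with any bounded law, independent of $\xi$.

One may also take all edge lengths equal to one, $\V=0$, $\X=V$ and $J_e=e$. This is the model with random vertex couplings of \cite{KP}, now on an arbitrary graph of quadratic growth. For the laws in corollary \ref{cor:all}, it is localized in every bounded interval at positive distance from $\{\pi^2n^2:n\ge1\}$.
\end{exa}

\begin{exa}[an open dense set of laws]
Fix a graph of quadratic growth, an operator $h$ as in theorem \ref{thm:graph}, and $c_\varrho>1/\pi$. Give the set of densities $p\le c_\varrho/(1+s^2)$ the $L^1$-topology. Consider those $p$ with $\|p-\nu*c_\gamma\|_{L^1}<\ep_0(\gamma)$ for some $\nu$ and $\gamma$. They form an open set, and each of them gives localization at all energies.

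This set is dense. First mix a given density with a small amount of $c_1$, so that the resulting $p$ satisfies $p\le c'/(1+s^2)$ with $c'<c_\varrho$. Then $p*c_\gamma\le c'(1+\gamma)/(1+s^2)$, and $p*c_\gamma\to p$ as $\gamma\to0$. Truncating $p*c_\gamma$ far out and normalizing shows that even the compactly supported members are dense. So bounded potentials are included.
\end{exa}

\begin{rem}[degrees slightly above two]
Suppose $|B(x,r)|\le cr^{D}$ for all $r\ge1$, and take $N_0$ from theorem \ref{thm:graph} with $\theta=2c$. If $N_0^{D-2}\le2$, the theorem applies. Thus, for fixed $c$ and $t$, any given strength of Cauchy disorder localizes all states once $D$ is close enough to two. This agrees with the prediction of the scaling theory that the critical disorder vanishes as the dimension decreases to two.
\end{rem}

\begin{rem}[what is not proved]\label{rem:limits}
The number $\ep_0$ is small, and our argument does not reach every density. In particular we do not recover the uniform law of \cite{O2}, or the alloy-type model of \cite{Sch} without impurities. The reality of the vertex conditions is essential to the proof, since it makes $P$ symmetric and $K^f$ antisymmetric. The bound on the localization length that the proof yields is far larger than the predicted one.
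\end{rem}

\end{document}
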